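\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{ass}{Assumption}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dv}{div}
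\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\adj}{adj}

\begin{document}

\title{Pointwise and uniform estimation of smooth optimal transport maps between rough densities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the minimax rate, at a point and in the supremum norm, for estimating an optimal transport map from two independent samples of size $n$. We work in the model of H\"utter and Rigollet: the map is strongly monotone and H\"older smooth of order $\alpha$ on the unit cube in $\R^d$, while the source density is merely bounded above and below. For all $\alpha>1$ and $d\ge2$ the rate is $n^{-\kappa+o(1)}$ with
\[
\kappa=\min\Big\{\frac{\alpha}{2\alpha+d-2},\ \frac{\alpha}{2(\alpha+1-\gamma)},\ \frac{\alpha^2}{d(\alpha+1-\gamma)}\Big\},
\]
where $\gamma\in(0,1)$ is the optimal De Giorgi--Nash exponent for scalar coefficients obeying the density bounds. The first entry is the known $L_2$-exponent. Thus estimation at a point can be polynomially harder than in $L_2$, by an amount which depends on the ratio of the density bounds. This is always so in the plane, where $\kappa$ is explicit. The $L_2$-exponent is attainable at a point for all density bounds if and only if $4\le d\le2\alpha(\alpha-1)$.

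The upper bound holds up to the boundary and is attained by an iterated local polynomial estimator on a data-driven mesh. The lower bounds use densities which focus an undetectable distant flow onto the point of interest.
\end{abstract}

\section{Introduction}

Let $P$ and $Q$ be compactly supported distributions on $\R^d$, and let $P$ have a Lebesgue density $p$. By the theorem of \citet{Bre} there is an essentially unique gradient $T=\nabla\varphi$ of a convex function which pushes $P$ forward to $Q$, the optimal transport map. Its estimation from independent samples $X_1,\ldots,X_n\sim P$ and $Y_1,\ldots,Y_n\sim Q$ is a basic problem of statistical optimal transport, surveyed by \citet{BMW}. In many applications the map is needed at given points: its values are multivariate quantiles in \citet{CGHH}, and predicted states of individual cells in \citet{Sch}.

The standard model is due to \citet{HR}. They assume that $T$ is strongly monotone and H\"older smooth of order $\alpha>1$, and that $p$ is bounded above and below on a cube. Neither density has to be smooth. For $d\ge2$ they show that the minimax rate in $L_2$ is $n^{-\alpha/(2\alpha+d-2)}$, up to logarithms. The minimax rates at a point and in the supremum norm have, to our knowledge, remained open in this model.

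\smallskip

Here we find the exponent of both rates, for every $\alpha>1$, every $d\ge2$ and all density bounds. In regression with a design density bounded above and below, the pointwise and the $L_2$-exponent agree, and the bounds only affect constants. Both statements fail for transport maps. For example, if $d=2$, $\alpha=2$ and $1/2\le p\le3/2$, the $L_2$-exponent is $1/2$, whereas the pointwise and uniform exponent is $3/7$. The reason is that the linearization of the problem is an elliptic equation with coefficient $p$, and for rough $p$ the gradients of its solutions can concentrate.

\smallskip

Earlier work falls into three groups. The first and largest treats integrated losses, by minimizing the empirical semi-dual criterion \citep{HR,DNP} or by plug-in methods \citep{DGS,MBNW24}. Recently \citet{GMS} obtained faster integrated rates for the potential $\varphi$ when the source density is smooth.

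A second approach deduces uniform bounds from integrated ones. In this way \citet{GS} derive local uniform rates for empirical quantile and rank maps, and they suggest that these may be improvable. In the present model, interpolation between the $L_2$-rate and the H\"older bound gives the exponent $2\alpha^2/((2\alpha+d-2)(2\alpha+d))$, the best that we can extract from the literature. It is always strictly smaller than the minimax exponent, and equals $1/3$ in the above example.

Third, \citet{MBNW23} linearize the Monge--Amp\`ere equation on the flat torus. They obtain pointwise rates with essentially the $L_2$-exponent and, for $d\ge3$, a central limit theorem. Both densities are assumed to be H\"older smooth of order larger than two. Our lower bounds show that such rates do not hold in general without regularity of the densities.

Our proofs use several known techniques. As in the density ratio estimator of \citet{HM}, we integrate local polynomials against one empirical measure and match the result with kernel averages of the other, which keeps the smoothness of the densities out of the bias. Their Gram matrix is inverted window by window. Its counterpart here is an elliptic operator with a nonlocal inverse, and controlling this inverse is the main task. Testing the push-forward relation with a solution of the linearized equation is also the method of \citet{GMS}. Unbiased estimation of the terms of a long Taylor expansion is in the spirit of \citet{RLTV}. Lower bounds by moment matching go back to \citet{LNS}; see \citet{AL} for their use with a rough design density.

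The estimator is constructed in Section \ref{sec:est}. Section \ref{sec:rates} states the upper and lower bounds and discusses the resulting rate. Section \ref{sec:proofs} proves the upper bound. The lower bounds and the technical lemmas are proved in the Appendix.

We use the following notation. Balls are written $B(x,r)$, with $B_r=B(0,r)$. For vector fields, $\ip FH=\int F\cdot H$ and
\[
\|F\|_{x,s}^2=\int|F(y)|^2\,|y-x|^s\dd y .
\]
We call $u$ $a$-harmonic if it is a weak solution of $\dv(a\nabla u)=0$. The constants in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on the model and on fixed tuning parameters. An event has \emph{overwhelming probability} if its complement has probability $O(n^{-c})$ for every $c$. We write $\xi\prec\xi'$ if, for every $c>0$, $\xi\le n^c\xi'$ with overwhelming probability, uniformly in the unknown parameters and in all free variables. This notation is also used for deterministic quantities. Throughout, $n$ is sufficiently large.

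\section{The local polynomial transport map estimator}\label{sec:est}

Let $d\ge2$, $\Omega=[0,1]^d$, $\alpha>1$ and $l=\lceil\alpha\rceil-1$. Fix constants $0<\rho_1<1<\rho_2$, $\rho_3>1$ and $\rho_4>0$.

\begin{ass}[Boundedness]\label{ass:p}
$P$ has a density $p$ on $\Omega$ with $\rho_1\le p\le\rho_2$.
\end{ass}

\begin{ass}[Smoothness]\label{ass:T}
$Q=T_\#P$, where $T=\nabla\varphi$ maps $\Omega$ onto $\Omega$ and
\begin{equation}\label{eq:T}
\rho_3^{-1}\mathrm I\preceq DT\preceq\rho_3\mathrm I,\qquad\|T-\id\|_{C^\alpha(\Omega)}\le\rho_4 .
\end{equation}
The norm controls the derivatives up to order $l$ and the H\"older constants of order $\alpha-l$ of those of order $l$.
\end{ass}

Denote the classes of these densities and maps by $\cP$ and $\cC$, and let $\cF=\cP\times\cC$. Both $p$ and $T$ are unknown.

Call a measurable function $\sigma$ \emph{admissible} if it takes values in $[\rho_1,\rho_2]$. The exponent $\gamma=\gamma_d(\rho_2/\rho_1)$ is the supremum of all $s>0$ for which there is a constant $C$ such that
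\begin{equation}\label{eq:gamma}
\osc_{B_r}u\le C\,r^s\,\osc_{B_1}u,\qquad0<r\le1,
\end{equation}
for all admissible $\sigma$ and all $\sigma$-harmonic $u$ on $B_1$. By the De Giorgi--Nash theorem, $\gamma>0$. \citet{PS} computed the planar value, and adding dummy variables shows that it is an upper bound in every dimension:
\begin{equation}\label{eq:PS}
0<\gamma_d(\rho_2/\rho_1)\le\gamma_2(\rho_2/\rho_1)=\frac4\pi\arctan\sqrt{\rho_1/\rho_2}<1 .
\end{equation}

We first remove the boundary. The following lemma is proved in Appendix \ref{app:lemmas}.

\begin{lemma}\label{lem:reflect}
Every $T\in\cC$ maps each face of $\Omega$ into itself. Its extension to $\R^d$ by reflection in the hyperplanes $\{x_i\in\Z\}$ is a $C^1$-diffeomorphism, and $T-\id$ is the gradient of a $(2\Z)^d$-periodic function. The derivative $DT$ obeys the bounds in \eqref{eq:T} and is H\"older continuous of order $\min(1,\alpha-1)$, uniformly over $\cC$.
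\end{lemma}

We therefore work on the torus $\TT=\R^d/(2\Z)^d$. We extend $p$, $P$ and $Q$ by reflection, and we let each observation enter an empirical measure together with its mirror images. All these measures have mass $2^d$, and still $Q=T_\#P$. Dyadic cubes $I\subset[-1,1)^d$ have side length $t_I\le1$, so that $T$ is of class $C^\alpha$ on each of them. For a bounded, symmetric and uniformly positive definite matrix field $a$ and for $F\in L_2$ let
\begin{equation}\label{eq:G}
\cG_aF=\nabla u,\qquad\text{where}\quad\ip{a\nabla u}{\nabla w}=\ip F{\nabla w}\quad\text{for all }w\in H^1(\TT).
\end{equation}
The operator $\cG_a$ is bounded and self-adjoint on $L_2$.

\smallskip

Fix $\gamma_-\in(0,\gamma)$ and $\varepsilon\in(0,1/4)$, and set
\[
\beta=d-2+2\gamma_-,\quad\theta=\frac{1-\gamma_-}2,\quad c_0=\frac1{2d(d+2)},\quad\eta=\frac14\min\Big\{\frac\varepsilon\alpha,\frac{c_0\min(1,\alpha-1)}{\alpha+1}\Big\},
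\]
\[
\delta=n^{-\eta},\qquad m=\lceil1/\eta\rceil,\qquad b_k=n^{-c_0}\delta^{k\theta},\qquad b_*=n^{\varepsilon-\min(1/2,\,\alpha/d)} .
\]
Let $N$ be the first index with $b_N<b_*$. It does not depend on $n$. Let $\cC_n\subset\cC$ be a finite $1/n$-net in the supremum norm. Let $K\ge0$ be a smooth kernel with integral one and support in $B_1$, and put $K_t=t^{-d}K(\cdot/t)$.

We construct random vector fields $U_0,\ldots,U_N$ which estimate $T$, together with known seminorms $\Gamma_k$ such that $b_k\Gamma_k(F)$ bounds the bias of $\ip F{U_k}$. The samples are split into a fixed number of blocks of equal size, and $P_n$, $Q_n$ always denote empirical measures of blocks which have not been used before. Each $U_k$ depends on pilot estimates, which generate a $\sigma$-field $\cD_k$, and on further blocks. A \emph{copy} of $U_k$ is computed with the same pilots and with new blocks, so that copies are i.i.d.\ given $\cD_k$.

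To start, let $U_0=\nabla\phi$ minimize $\int\phi\dd P_n+\int\phi^*\dd Q_n$ over $\cC_n$. Here the integrals are over $\Omega$, and $\phi^*(y)=\sup_{x\in\Omega}(x\cdot y-\phi(x))$. This is the semi-dual criterion of \citet{HR}. Let $\cD_0$ be generated by $U_0$, and let $\Gamma_0(F)=\|F\|_1$. For $k<N$ we pass from $k$ to $k+1$ in three steps.

\smallskip
\noindent\emph{Mesh.} For a dyadic cube $I$ let
\[
A_k(I)=\max\Big\{1,\ \sup\big\{\Gamma_k(F)\mid F=0\text{ outside }I,\ \|F\|_2\le t_I^{-d/2}\big\}\Big\}.
\]
Call $I$ \emph{bad} if $t_I^\alpha<b_kA_k(I)$, and define the $1$-Lipschitz function
\[
L(x)=\sup_{I\text{ bad}}\big((2+\sqrt d)\,t_I-\dist(x,I)\big).
\]
It is bounded away from zero, since all small cubes are bad. The \emph{cells} are the maximal dyadic cubes with $t_I\le\inf_IL$. They partition $\TT$. Let $\Pi$ be the $L_2$-projection onto the vector fields which are polynomials of degree at most $l$ on each cell. Let $\cE$ be the set of points $x$ within distance $\delta L(x)$ of the boundary of their cell.

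\smallskip
\noindent\emph{Pilots.} Take a copy $U^0$ of $U_k$, and let $S$ minimize $\sup_\TT|S-\Pi U^0|/L$ over $\cC_n$. Choose a smooth bandwidth function $\ell$ on $\TT$ with
\begin{equation}\label{eq:ell}
\delta L\lesssim\ell\circ S\le\delta L/(2\rho_3),\qquad|D^j\ell|\lesssim\delta^j\ell^{1-j}\quad(j\ge1).
\end{equation}
For this one smooths the Lipschitz function $L\circ S^{-1}$ with a Whitney partition of unity, as for the regularized distance in \citet[Chapter VI]{Stein}, and multiplies by a small multiple of $\delta$. Set
\[
\bar K(y,x)=K_{\ell(y)}\big(S(x)-y\big)\det DS(x).
\]
Let $\hat p(x)$ be the point of $[\rho_1,\rho_2]$ nearest to $\int\bar K(S(z),x)\dd P_n(z)$, and let $a=\hat p\,(DS)^{-1}$. The $\sigma$-field $\cD_{k+1}$ is generated by $\cD_k$, $S$ and $\hat p$.

\smallskip
\noindent\emph{Update.} Take further copies $U^1,\ldots,U^m$ of $U_k$, and let $V^i=\Pi U^i-S$. For $w\in H^1(\TT)$ write $W(y)=\int\bar K(y,x)w(x)\dd x$. Let $u\in H^1(\TT)$ solve
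\begin{equation}\label{eq:update}
\ip{a\nabla u}{\nabla w}=\ip{aV^1}{\nabla w}+\int W\dd Q_n-\sum_{j=0}^m\frac1{j!}\int D^jW(S(x))\big[V^1(x),\ldots,V^j(x)\big]\dd P_n(x)
\end{equation}
for all $w$. The right side is continuous in $w$ and vanishes for constant $w$, so $\nabla u$ exists and is unique. Define
\begin{equation}\label{eq:new}
U_{k+1}=S+\nabla u,\qquad\Gamma_{k+1}(F)=\int g\,|\cG_aF|,\qquad\text{where}\quad g=(1+\delta^{-\theta}1_\cE)\,L^\alpha/b_k .
\end{equation}

Finally, for a dyadic number $h\in[1/n,1]$ let $\Pi_h$ be the projection onto piecewise polynomials of degree at most $l$ on the cubes of side $h$. The estimator $\hat T_h(x)$ is the point of $\Omega$ nearest to $\Pi_hU_N(x)$.

\begin{remark}[Population version]
We have $\int W\dd Q=\int W(T)\dd P$ for every $W$, however rough $p$ is. If $P_n$, $Q_n$ and $V^i$ in \eqref{eq:update} are replaced by $P$, $Q$ and $T-S$, the last two terms therefore cancel up to a Taylor remainder, and the update returns $T$. The right side is multilinear in independent inputs. Hence only the bias of the $V^i$ enters the bias of $U_{k+1}$, and their much larger stochastic error does not.
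\end{remark}

\begin{remark}[Role of the mesh]
The Taylor expansion requires the error of $S$ to be smaller than the bandwidth. Near points where $\cG_a$ amplifies errors, the bandwidth must therefore be large. The numbers $A_k(I)$ locate these points. Lemma \ref{lem:amp} below shows that they occupy so little volume that coarsening the mesh there costs only logarithmic factors.
\end{remark}

\section{Rates of convergence}\label{sec:rates}

We begin with the bias and the stochastic error of the iterates. Write $\bar U_k=\E[U_k\mid\cD_k]$, and introduce the Morrey norm
\[
\|g\|_*^2=\sup_{x\in\TT,\ 0<r\le1}r^{-\beta}\int_{B(x,r)}g^2 .
\]

\begin{proposition}[Bias and stochastic error]\label{prop:main}
Let $(p,T)\in\cF$ and $0\le k\le N$. There is an event in $\cD_k$ of overwhelming probability on which, conditionally on $\cD_k$, for each $F\in L_2$, each $x\in\TT$ and each dyadic $t\in[1/n,1]$,
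\begin{align}
|\ip F{\bar U_k-T}|&\lesssim b_k\,\Gamma_k(F),\label{eq:bias}\\
|\ip F{U_k-\bar U_k}|&\prec n^{-1/2}\min\big\{\Gamma_k(F)^{2/d}\,\|F\|_2^{1-2/d},\ \|F\|_{x,\min(\beta,2)}\big\},\label{eq:noise}\\
\Big\|\sum_{t_I=t}A_k(I)1_I\Big\|_*&\prec1.\label{eq:A}
\end{align}
\end{proposition}

\begin{theorem}[Bound on the uniform risk]\label{th:upper}
There is a constant $C$, depending only on $d$, $\alpha$, $\rho_1,\ldots,\rho_4$, $\gamma_-$, $\varepsilon$ and $K$, such that for all dyadic $h\in[1/n,1]$,
\[
\sup_{(p,T)\in\cF}\E\Big[\sup_{x\in\Omega}|\hat T_h(x)-T(x)|\Big]\le C\,n^{2\varepsilon}\Big(h^\alpha+n^{-1/2}h^{1-d/2}+\big(n^{-1/2}+n^{-\alpha/d}\big)h^{\gamma_--1}\Big).
\]
\end{theorem}

Balancing $h^\alpha$ against each of the other terms leads to the exponents
\[
\kappa_1=\frac\alpha{2\alpha+d-2},\qquad\kappa_2=\frac\alpha{2(\alpha+1-\gamma)},\qquad\kappa_3=\frac{\alpha^2}{d(\alpha+1-\gamma)} .
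\]
None of them can be improved, even at a single point.

\begin{theorem}[Lower bounds]\label{th:lower}
Let $x_0$ be an interior point of $\Omega$. For every $\kappa'>\min(\kappa_1,\kappa_2,\kappa_3)$ and all large $n$,
\[
\inf_{\hat T}\sup_{(p,T)\in\cF}\E\big[|\hat T(x_0)-T(x_0)|\big]\ge n^{-\kappa'},
\]
where $\hat T$ ranges over all measurable functions of the two samples.
\end{theorem}

\begin{corollary}[Minimax rates]\label{cor:rate}
Let $d\ge2$, $\alpha>1$ and $\kappa=\min(\kappa_1,\kappa_2,\kappa_3)$. For every interior point $x_0$ of $\Omega$,
\[
\inf_{\hat T}\sup_{\cF}\E\big[|\hat T(x_0)-T(x_0)|\big]=n^{-\kappa+o(1)},\qquad
\inf_{\hat T}\sup_{\cF}\E\Big[\sup_\Omega|\hat T-T|\Big]=n^{-\kappa+o(1)} .
\]
\end{corollary}

\begin{remark}[Comparison with the $L_2$-rate]
We have $\kappa=\kappa_1$ if and only if
\[
2(1-\gamma)\le d-2\qquad\text{and}\qquad d(1-\gamma)\le2\alpha(\alpha-1).
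\]
By \eqref{eq:PS}, $\gamma\to0$ as $\rho_2/\rho_1\to\infty$. So $\kappa=\kappa_1$ holds for all density bounds exactly if $4\le d\le2\alpha(\alpha-1)$. For fixed $\alpha$ and fixed density bounds, however close to one, $\kappa=\kappa_3<\kappa_1$ in all sufficiently high dimensions. In the plane,
\[
\kappa=\frac{\alpha}{2\alpha+2-\frac8\pi\arctan\sqrt{\rho_1/\rho_2}}<\frac12=\kappa_1 .
\]
\end{remark}

\begin{remark}[The least favourable densities]
The exponent $\kappa_1$ comes from the usual local perturbation of $T$. For the other two we construct a density which turns a distant flow of size $b$ into a displacement of size about $bh^{\gamma-1}$ on $B(x_0,h)$. Smoothness of $T$ permits this as long as $bh^{\gamma-1}\lesssim h^\alpha$. A smooth flow of size $n^{-1/2}$ is undetectable, which gives $\kappa_2$. A flow of size about $n^{-\alpha/d}$ can be hidden in joint oscillations of $p$ and $T$ below the spacing $n^{-1/d}$ of the observations, which gives $\kappa_3$.
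\end{remark}

\begin{remark}[Scope]
\citet{HR} take $\rho_1=1/M$ and $\rho_2=M$, and impose their bounds on $T$ on a larger cube. Their class is contained in one of ours. The maps in our lower bounds are smooth on $\R^d$ and tend to the identity in $C^\alpha$. Hence Corollary \ref{cor:rate} also holds for their class, provided the identity satisfies their bounds strictly. We do not determine the factors $n^{o(1)}$. The estimator uses the model parameters, and we make no claim about its computational cost.
\end{remark}

\section{Proofs}\label{sec:proofs}

This section contains the proofs of Proposition \ref{prop:main}, Theorem \ref{th:upper} and Corollary \ref{cor:rate}. Here and in the Appendix we use the standard interior estimates for divergence form equations \citep{GT,GM}. For measurable coefficients these are Caccioppoli's inequality and De Giorgi's local bounds on the supremum and on a H\"older norm. For smooth coefficients they are the $W^{1,s}$ and Schauder estimates.

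\subsection{Preparatory lemmas}

In the next two lemmas, $a=\sigma\,(DS)^{-1}$ with $\sigma$ admissible and $S\in\cC$, and the constants do not depend on $\sigma$ or $S$. The proofs are in Appendix \ref{app:lemmas}.

\begin{lemma}\label{lem:weight}
If $|s|<d-2+2\gamma$, then $\|\cG_aF\|_{x,s}\lesssim\|F\|_{x,s}$ for all $x\in\TT$ and $F\in L_2$.
\end{lemma}

\begin{lemma}\label{lem:amp}
Let $g\ge0$, and let $A(I)$ be the supremum of $\int g|\cG_aF|$ over all $F$ which vanish outside $I$ and satisfy $\|F\|_2\le t_I^{-d/2}$. For every dyadic $t\le1$,
\[
\Big\|\sum_{t_I=t}A(I)1_I\Big\|_*\lesssim\log(2/t)\,\|g\|_* .
\]
\end{lemma}

\begin{lemma}\label{lem:sob}
If $w\in H^1(\TT)$ has mean zero, then $\|w\|_2\lesssim\|\nabla w\|_1^{2/d}\|\nabla w\|_2^{1-2/d}$, and $\|w\|_2\lesssim\|\nabla w\|_{x,2}$ for all $x\in\TT$.
\end{lemma}

We also use the following consequence of scaling. Let $F_{I,j}$ be $t_I^{-d/2}$ times the elements of an orthonormal basis of the polynomial vector fields of degree at most $l$ on $I$, and let $\Pi_I$ be the projection onto this space. Then on $I$,
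\begin{equation}\label{eq:poly}
|\Pi_IV|+t_I|D\Pi_IV|\lesssim\max_j|\ip{F_{I,j}}V|,\qquad|\Pi_IT-T|+t_I|D(\Pi_IT-T)|\lesssim t_I^\alpha .
\end{equation}
The second bound follows by applying the first to $T$ minus its Taylor polynomial.

\subsection{Proofs of Proposition \ref{prop:main}, Theorem \ref{th:upper} and Corollary \ref{cor:rate}}

\begin{proof}[Proof of Proposition \ref{prop:main}]
We use induction on $k$. For $k=0$ we have $U_0=\bar U_0$ and $A_0\equiv1$, so only \eqref{eq:bias} needs proof. For $\nabla\phi\in\cC$, the population semi-dual criterion exceeds its value at $T$ by
\[
\int_\Omega\big(\phi(x)+\phi^*(T(x))-x\cdot T(x)\big)\dd P(x)\asymp\|\nabla\phi-T\|_2^2 .
\]
Indeed, the integrand is the Bregman divergence of $\phi$ between $x$ and $(\nabla\phi)^{-1}(T(x))$. All $\phi$ and $\phi^*$ are $\sqrt d$-Lipschitz. The expected Wasserstein-$1$ distance between a law on $\Omega$ and its empirical measure is $O(n^{-1/d}\log n)$ \citep{FG}. With the bounded differences inequality we obtain $\|U_0-T\|_2^2\prec n^{-1/d}$. Since $U_0-T$ is Lipschitz, $\|U_0-T\|_\infty^{d+2}\lesssim\|U_0-T\|_2^2$. Hence $\|U_0-T\|_\infty\le b_0$ with overwhelming probability.

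Now suppose that the claims hold for some $k<N$, and work on the corresponding event.

\smallskip
\noindent\emph{Step 1: The mesh.} By \eqref{eq:A},
\begin{equation}\label{eq:Amax}
A_k(I)\prec t_I^{(\beta-d)/2}=t_I^{\gamma_--1},\qquad t_I\ge1/n .
\end{equation}
So bad cubes satisfy $t_I^{\alpha+1}\prec b_0$, and $L\prec b_0^{1/(\alpha+1)}$. If $I$ is bad, then $L\ge2t_I$ on its parent. By maximality, no cell is bad. Maximality and the Lipschitz property also give $L\le(2+2\sqrt d)t_I$ on a cell $I$. Thus on each cell
\begin{equation}\label{eq:cell}
b_k\le b_kA_k(I)\le t_I^\alpha,\qquad t_I\le L\lesssim t_I .
\end{equation}
In particular $L\ge b_*^{1/\alpha}\ge n^{\varepsilon/\alpha-1/d}$. The choice of $\eta$ now yields
\begin{equation}\label{eq:scales}
L^{\min(1,\alpha-1)}\le\delta^3,\qquad n(\delta L)^d\ge\delta^{-3}.
\end{equation}

\smallskip
\noindent\emph{Step 2: Proof of \eqref{eq:A}.} By the definition of $L$ and of bad cubes,
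\[
L(x)^\alpha\lesssim b_k+b_k\sum_{t\ge b_k^{1/\alpha}}\ \sum_{t_I=t}A_k(I)\,1\big\{\dist(x,I)\le(2+\sqrt d)t\big\}.
\]
There are $O(\log n)$ dyadic values of $t$, and each inner sum is dominated by a bounded number of translates of the function in \eqref{eq:A}. Hence $\|L^\alpha\|_*\prec b_k$. We claim that
\begin{equation}\label{eq:layer}
\|1_\cE L^\alpha\|_*\lesssim\delta^\theta\|L^\alpha\|_* .
\end{equation}
Consider a ball $B$ of radius $r$. The cells with $t_I\le r$ which meet $B$ lie in a fixed dilate of $B$, and $\cE$ covers a fraction $O(\delta)$ of each. They contribute $O(\delta r^\beta\|L^\alpha\|_*^2)$ to $\int_B1_\cE L^{2\alpha}$. Only a bounded number of cells with $t=t_I>r$ meet $B$. For these the volume of $B\cap I\cap\cE$ is at most a multiple of
\[
\min(r^d,\delta tr^{d-1})\le\delta^{2\theta}(r/t)^{d-2\theta}t^d\le\delta^{2\theta}(r/t)^\beta t^d,
\]
and $t^{2\alpha+d}\lesssim t^\beta\|L^\alpha\|_*^2$. This proves \eqref{eq:layer}. So the function $g$ in \eqref{eq:new} satisfies $\|g\|_*\prec1$, and Lemma \ref{lem:amp} gives \eqref{eq:A} for $k+1$.

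\smallskip
\noindent\emph{Step 3: The pilots.} Let $\Delta=\Pi\bar U_k-T$. By \eqref{eq:bias}, \eqref{eq:poly} and \eqref{eq:cell}, inside each cell
\begin{equation}\label{eq:Delta}
|\Delta|+L|D\Delta|\lesssim L^\alpha\le\delta^3L .
\end{equation}
On a cell of side $t$, the first bound in \eqref{eq:noise} gives
\[
\sup|\Pi(U_k-\bar U_k)|\prec n^{-1/2}(t^\alpha/b_k)^{2/d}\,t^{1-d/2}\le t\cdot n^{-1/2}t^{\alpha-d/2}/b_k\le t\,n^{-\varepsilon}\le\delta^3t .
\]
For $\alpha\ge d/2$ the third inequality follows from $b_k\ge n^{\varepsilon-1/2}$. For $\alpha<d/2$ it follows from $t^{\alpha-d/2}/b_k\le b_k^{-d/(2\alpha)}$ and $b_k\ge n^{\varepsilon-\alpha/d}$. There are $O(n)$ cells. So with overwhelming probability $|\Pi U^i-T|\le\delta^2L$ on $\TT$ for $i=0,\ldots,m$. Put $v=T-S$ and $\bar v=\Pi\bar U_k-S=v+\Delta$. As $1/n\le\delta^2L$, the definition of $S$ gives $|v|\le3\delta^2L$, and therefore
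\begin{equation}\label{eq:small}
|v|,\ |\bar v|,\ |V^1|,\ldots,|V^m|\ \le\ 4\delta^2L .
\end{equation}

Next let $\bar p(x)=\int\bar K(S(z),x)p(z)\dd z$. If $\bar K(S(z),x)\ne0$, then by \eqref{eq:ell}
\begin{equation}\label{eq:supp}
|z-x|\le\delta L(z)/2\le\delta L(x).
\end{equation}
For such $z$, both $\ell(S(z))/\ell(S(x))$ and $\det DS(x)/\det DS(z)$ equal $1+O(\delta)$, by \eqref{eq:ell}, Lemma \ref{lem:reflect} and \eqref{eq:scales}. Substituting $y=S(z)$ shows that $\int\bar K(S(z),x)\dd z=1+O(\delta)$. Hence $\bar p$ is within $O(\delta)$ of $[\rho_1,\rho_2]$. By \eqref{eq:scales}, Bernstein's inequality and a union bound over a grid of polynomial size,
\[
\sup_y\Big|\int K_{\ell(S(z))}(y-S(z))\dd(P_n-P)(z)\Big|\prec\delta^{3/2}.
\]
Thus with overwhelming probability
\begin{equation}\label{eq:phat}
\|\hat p-\bar p\|_\infty\lesssim\delta .
\end{equation}
From now on we condition on $\cD_{k+1}$ and assume \eqref{eq:phat} and the bounds on $v$ and $\bar v$ in \eqref{eq:small}. The fields $V^1,\ldots,V^m$ are then i.i.d.\ with mean $\bar v$.

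\smallskip
\noindent\emph{Step 4: Test functions.} Fix $F$, and let $w$ have mean zero and $\nabla w=\cG_aF$. Then $\ip F{\nabla u}$ equals the left side of \eqref{eq:update}. Since $v$ is a periodic gradient, also $\ip Fv=\ip{av}{\nabla w}$.

Write $\av f(x)$ for the average of $|f|$ over $B(x,\delta L(x))$. By Fubini's theorem, $\int L^\alpha\av f\lesssim\int L^\alpha|f|$. By \eqref{eq:ell}, $|D_y^j\bar K(y,x)|\lesssim\ell(y)^{-d-j}$. Moreover $\int\bar K(y,x)\dd x=1$, so for $j\ge1$ we may subtract a constant from $w$ in $D^jW$ and apply Poincar\'e's inequality. For $|y-S(x)|\le4\delta^2L(x)$ this gives
\begin{equation}\label{eq:W}
|D^jW(y)|\lesssim\frac{\av w(x)}{(\delta L(x))^{j}}\quad(j\ge0),\qquad|D^jW(y)|\lesssim\frac{\av\nabla w(x)}{(\delta L(x))^{j-1}}\quad(j\ge1).
\end{equation}
Differentiating $W(y)=\int(w\circ S^{-1})(y+\ell(y)\xi)K(\xi)\dd\xi$ and using $|\nabla\ell|\lesssim\delta$, we also find
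\begin{equation}\label{eq:gradW}
\nabla W(S(z))=\int\bar K(S(z),x)\,DS(x)^{-1}\nabla w(x)\dd x+O\big(\delta\av\nabla w(z)\big).
\end{equation}

\smallskip
\noindent\emph{Step 5: Proof of \eqref{eq:bias}.} Take expectations in \eqref{eq:update}, and expand $\int W\dd Q=\int W(S+v)\dd P$ to order $m$, with remainder $\mathcal R$. This yields
\begin{align*}
\ip F{\bar U_{k+1}-T}={}&\ip{a\Delta}{\nabla w}-\int\nabla W(S)\cdot\Delta\dd P\\
&-\sum_{j=2}^m\frac1{j!}\int\big(D^jW(S)[\bar v,\ldots,\bar v]-D^jW(S)[v,\ldots,v]\big)\dd P+\int\mathcal R\dd P .
\end{align*}
By \eqref{eq:Delta}, \eqref{eq:small} and \eqref{eq:W}, the $j$th integrand is $O(\delta^{j-1}L^\alpha\av\nabla w)$. Further $|\mathcal R|\lesssim\delta^{m+2}L\av\nabla w$, and $\delta^m\le1/n\le L^\alpha$. So the second line is $O(\delta\int L^\alpha|\nabla w|)$. By \eqref{eq:gradW}, up to an error of the same order the first line equals
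\[
\int\Big(\hat p(x)\Delta(x)-\int\bar K(S(z),x)\Delta(z)p(z)\dd z\Big)\cdot DS(x)^{-1}\nabla w(x)\dd x .
\]
The bracket is
\[
(\hat p-\bar p)(x)\Delta(x)+\int\bar K(S(z),x)\big(\Delta(x)-\Delta(z)\big)p(z)\dd z,
\]
which is always $O(L(x)^\alpha)$. If $x\notin\cE$, then by \eqref{eq:supp} only points $z$ in the cell of $x$ contribute, and the bracket is $O(\delta L(x)^\alpha)$ by \eqref{eq:Delta} and \eqref{eq:phat}. Altogether
\[
|\ip F{\bar U_{k+1}-T}|\lesssim\int(\delta+1_\cE)L^\alpha|\nabla w|\le b_{k+1}\Gamma_{k+1}(F).
\]

\smallskip
\noindent\emph{Step 6: Proof of \eqref{eq:noise}.} Let $\psi=\sum_{j=0}^mD^jW(S)[V^1,\ldots,V^j]/j!$. Replacing $V^1,V^2,\ldots$ by $\bar v$ one at a time, we obtain
\begin{equation}\label{eq:decomp}
\ip F{U_{k+1}-\bar U_{k+1}}=\int W\dd(Q_n-Q)-\int\psi\dd(P_n-P)+\sum_{i=1}^m\ip{\Pi H_i}{U^i-\bar U_k},
\end{equation}
where
\[
H_i=1\{i=1\}\,a\nabla w-p\sum_{j=i}^m\frac1{j!}D^jW(S)[\bar v,\ldots,\bar v,\,\cdot\,,V^{i+1},\ldots,V^j].
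\]
Under \eqref{eq:small} we have $|W\circ T|+|\psi|\lesssim\av w$. Also $\|\av w\|_2\lesssim\|w\|_2$, and $\|\av w\|_\infty\lesssim n^{1/2}\|w\|_2$ by \eqref{eq:scales}. Bernstein's inequality, applied conditionally on the $V^i$, shows that the first two terms in \eqref{eq:decomp} are $\prec n^{-1/2}\|w\|_2$. Let $s=\min(\beta,2)$. Since $g\ge1$, Lemmas \ref{lem:sob} and \ref{lem:weight} give
\[
\|w\|_2\lesssim\Gamma_{k+1}(F)^{2/d}\|F\|_2^{1-2/d},\qquad\|w\|_2\lesssim\|\nabla w\|_{x,s}\lesssim\|F\|_{x,s}.
\]

The field $H_i$ is independent of $U^i$, and $|H_i|\lesssim|\nabla w|+\av\nabla w$ with overwhelming probability. Both $\av$ and $\Pi$ are dominated by a multiple of the Hardy--Littlewood maximal operator. The latter is bounded on $L_2$ and, as $0<s<d$, for the norm $\|\cdot\|_{x,s}$ \citep{Muck}. With Lemma \ref{lem:weight} it follows that $\|\Pi H_i\|_2\lesssim\|F\|_2$ and $\|\Pi H_i\|_{x,s}\lesssim\|F\|_{x,s}$. Summing over the cells and using \eqref{eq:poly} and \eqref{eq:cell},
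\[
\Gamma_k(\Pi H_i)\le\sum_IA_k(I)\,t_I^{d/2}\|1_I\Pi H_i\|_2\lesssim\sum_IA_k(I)\int_I|H_i|\lesssim\frac1{b_k}\int L^\alpha|\nabla w|\le\Gamma_{k+1}(F).
\]
We may therefore bound the remaining terms in \eqref{eq:decomp} by applying \eqref{eq:noise} for $k$ conditionally on $H_i$. This gives \eqref{eq:noise} for $k+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:upper}]
Apply Proposition \ref{prop:main} with $k=N$ to $F=F_{I,j}$, where $t_I=h$, and with $x\in I$. By \eqref{eq:A}, as in \eqref{eq:Amax}, the bias is $\prec b_*h^{\gamma_--1}$. By the second bound in \eqref{eq:noise}, the stochastic error is
\[
\prec n^{-1/2}h^{(\min(\beta,2)-d)/2}=n^{-1/2}\max\big(h^{\gamma_--1},h^{1-d/2}\big).
\]
A union bound over the cubes and \eqref{eq:poly} give
\[
\|\Pi_hU_N-T\|_\infty\prec h^\alpha+b_*h^{\gamma_--1}+n^{-1/2}h^{1-d/2}.
\]
Projection onto $\Omega$ does not increase the error and makes it at most $\sqrt d$, so we may take expectations.
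\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rate}]
For $h\asymp n^{-\kappa/\alpha}$ we have $n^{-1/2}h^{1-d/2}\lesssim h^\alpha$ and $n^{-1/2}+n^{-\alpha/d}\lesssim h^{\alpha+1-\gamma}$. Theorem \ref{th:upper} then bounds the uniform risk by a multiple of $n^{2\varepsilon}h^{\alpha-(\gamma-\gamma_-)}$, where $\varepsilon$ and $\gamma-\gamma_-$ are arbitrarily small. The uniform risk dominates the pointwise risk, and Theorem \ref{th:lower} completes the proof.
\end{proof}

\appendix

\section{Proof of Theorem \ref{th:lower}}\label{app:lower}

The tuning parameters of Section \ref{sec:est} play no role here, and we reuse their letters. Let $0<\gamma_-<\gamma<\gamma_+<1$ and $\beta=d-2+2\gamma_-$. For a scalar coefficient $\sigma$ on $\Omega$, define $\cG_\sigma$ by \eqref{eq:G} with $\Omega$ in place of $\TT$. This is the torus operator applied to reflected data. Lemma \ref{lem:weight} remains true on $\Omega$: for $s<0$ because reflection out of $\Omega$ does not decrease the distance to $x\in\Omega$, and for $s>0$ by duality.

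The first lemma, proved in Appendix \ref{app:lemmas}, shows that the exponent $\gamma$ is nearly attained by densities which are smooth on the scale of the distance to $x_0$.

\begin{lemma}[Focusing densities]\label{lem:focus}
There are a closed ball $B'$ in the interior of $\Omega$ with $x_0\notin B'$, a smooth field $F_0$ supported in the interior of $B'$, and for all small $h$ smooth densities $p_h\in\cP$ with the following properties. We have $p_h=1$ on $B(x_0,h)$ and on a fixed neighbourhood of $B'\cup\partial\Omega$, and
\[
|D^jp_h(x)|\lesssim(|x-x_0|+h)^{-j}\quad(j\ge1),\qquad|\cG_{p_h}F_0(x_0)|\gtrsim h^{\gamma_+-1}.
\]
\end{lemma}

Write $\cG=\cG_{p_h}$. Fix $\eta>0$. Let $h,\ell\in[1/n,1]$ and $\tau\ge0$, where $h$ and $\tau$ are bounded by a negative power of $n$, and suppose that
\begin{equation}\label{eq:par}
b:=n^{-\eta}h^{\alpha+1-\gamma_-}\le\min\big(n^{-\eta}\ell^\alpha,\ \ell h^{\alpha-1}\big).
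\end{equation}

\begin{lemma}[Perturbed maps]\label{lem:pert}
Let the function $Z$ and the field $F$ be smooth and supported in $B'$, with $\int Z=0$, $|D^jZ|\lesssim\ell^{-j}$ and $|D^jF|\lesssim b\ell^{-j}$ for all $j\ge0$. Put $p=p_h+\tau Z$ and $q=p-\dv F$, and fix $k\ge0$. Then $p\in\cP$, $q$ is a probability density, and there is $T\in\cC$ such that $T_\#P$ is within $n^{-3}$ of $q$ in total variation and
\begin{equation}\label{eq:exp}
\Big|T(x_0)-x_0-\sum_{j=0}^k(-\tau)^j\,\cG(Z\cG)^jF(x_0)\Big|\prec\big(\tau^{k+1}+h^{\alpha-1}\big)\,b\,h^{\gamma_--1}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\nu=h^{\alpha-1}$. The claims on $p$ and $q$ hold because $p_h=1$ on $B'$, $\tau\to0$ and $|\dv F|\lesssim\nu$. Set
\[
\omega(x)=(|x-x_0|+h)^{\gamma_--1},\qquad\lambda(x)=\min\big(|x-x_0|+h,\ \dist(x,B')+\ell\big).
\]
Near $B'$ we have $\omega\asymp1$ and $\lambda\gtrsim\ell$, and elsewhere $\lambda\asymp|x-x_0|+h$. So \eqref{eq:par} gives
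\begin{equation}\label{eq:sizes}
b\,\omega\lambda^{-1}\lesssim\nu,\qquad b\,\omega\lambda^{-\alpha}\lesssim n^{-\eta}.
\end{equation}
Write $V=\cO(s)$ if the reflected extension of the field $V$ is smooth and $|D^jV|\prec s\,\omega\lambda^{-j}$ on $\Omega$ for every $j\ge0$.

We first show that $V=\cO(s)$ implies $\cG V=\cO(s)$. Since $\|\omega\|_{x_0,-\beta}^2\lesssim\log n$, Lemma \ref{lem:weight} gives $\|\cG V\|_{x_0,-\beta}\prec s$. Hence for a small constant $c$, the root mean square of $\cG V$ over $B(x,c(|x-x_0|+h))$ is $\prec s\,\omega(x)$. After rescaling this ball to unit size, $p_h$ has bounded derivatives. By the interior $W^{1,r}$ estimate, the $L_r$-mean obeys the same bound for each $r<\infty$. So the $L_r$-mean over $B(x,c\lambda(x)/2)$ is $\prec n^{d/r}s\,\omega(x)$. As $r$ is arbitrary, the Schauder estimates on the latter ball give the claim.

The columns of $\adj(\mathrm I+tDv)$ are divergence free. Therefore the $t$-derivative of $q(x+tv)\det(\mathrm I+tDv)$ is the divergence of $q(x+tv)\adj(\mathrm I+tDv)v$. Integrating over $t$ yields
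\begin{equation}\label{eq:MA}
q(x+v)\det(\mathrm I+Dv)-p=\dv\big(p_hv+\tau Zv+\cN(v)-F\big),
\end{equation}
where
\[
\cN(v)=\int_0^1\big(q(x+tv)\adj(\mathrm I+tDv)-p(x)\mathrm I\big)v\dd t .
\]
We have $|D^jq|\lesssim\lambda^{-j}$ and $|D^j(q-p)|\lesssim\nu\lambda^{-j}$. If $v=\cO(b)$, then $|D^jv|\prec\nu\lambda^{1-j}$ by \eqref{eq:sizes}, so the matrix in $\cN(v)$ has $j$th derivatives $\prec\nu\lambda^{-j}$. If also $v'=\cO(b)$ and $v-v'=\cO(s)$, the two matrices differ by a term with $j$th derivatives $\prec s\,\omega\lambda^{-1-j}$. Thus $\cN(v)-\cN(v')=\cO(\nu s)$.

Define $v_0=0$ and $v_{j+1}=\cG(F-\tau Zv_j-\cN(v_j))$. By induction, for each fixed $J$,
\[
v_{J+1}-v_J=\cO\big(b(\tau+\nu)^J\big),\qquad v_J=\sum_{j<J}(-\tau)^j\cG(Z\cG)^jF+\cO(\nu b).
\]
Let $T=\id+v_J$ with $J>k$. Then \eqref{eq:exp} holds. By \eqref{eq:sizes}, $|D^jv_J|\prec n^{-\eta}\lambda^{\alpha-j}$. Using this with $j=l+1$ for $|x-y|\le\lambda(x)/2$, and with $j=l$ for the other pairs $x,y$, we get $\|v_J\|_{C^\alpha}\prec n^{-\eta}$. So $T$ is a gradient which satisfies \eqref{eq:T}. It extends to a diffeomorphism of $\R^d$ which is close to the identity and commutes with the reflections. Hence $T(\Omega)=\Omega$ and $T\in\cC$.

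Finally, $T$ pushes the density $q(T)\det DT$ forward to $q$. By \eqref{eq:MA} this density differs from $p$ by $\dv(p_h(v_J-v_{J+1}))$, which is at most $n^{-3}$ in absolute value if $J$ is a sufficiently large constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:lower}]
We may restrict attention to estimators with values in $\Omega$.

\smallskip
\noindent\emph{The exponent $\kappa_1$.} We use the perturbation of \citet{HR}. Let $p=1$ and $h=n^{-1/(2\alpha+d-2)}$. Compare $\id$ with $T(x)=x+ch^\alpha(\nabla\psi)((x-x_0)/h)$, where $\psi\in C_c^\infty(B_1)$ and $\nabla\psi(0)\ne0$. For small $c$ we have $T\in\cC$. The density of $T_\#P$ is $1+O(ch^{\alpha-1})$ on $B(x_0,h)$ and $1$ elsewhere, so its $\chi^2$-divergence from $P$ is $O(c^2/n)$. The two-point method \citep[Chapter 2]{Tsy} gives a lower bound of order $h^\alpha=n^{-\kappa_1}$.

\smallskip
\noindent\emph{The exponent $\kappa_2$.} Let $\eta<1/2$, $\ell=1$, $\tau=0$ and $b=cn^{-1/2}$, and define $h$ by the equality in \eqref{eq:par}. The inequality there holds. Apply Lemma \ref{lem:pert} with $F=\pm bF_0$, and call the resulting maps $T_\pm$. The $\chi^2$-divergence between the two densities $q$ is $O(c^2/n)$. So for small $c$ the total variation distance between the two laws of the data is at most $1/2$. If $\gamma_+-\gamma_-<\alpha-1$, then \eqref{eq:exp} and Lemma \ref{lem:focus} give
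\[
|T_+(x_0)-T_-(x_0)|\gtrsim bh^{\gamma_+-1}=n^{-\eta}h^{\alpha+\gamma_+-\gamma_-}.
\]
The minimax risk is at least of this order, and its exponent tends to $\kappa_2$ as $\eta\to0$ and $\gamma_\pm\to\gamma$.

\smallskip
\noindent\emph{The exponent $\kappa_3$.} We may assume $\alpha\le d/2$, since otherwise $\kappa_3>\kappa_2$. Let $\eta\le(\alpha-1)/(2d)$ be small, and put
\[
\ell=n^{-1/d-\eta},\qquad b=n^{-\eta}\ell^\alpha,\qquad h=\ell^{\alpha/(\alpha+1-\gamma_-)}\in[\ell,\ell^{1/2}].
\]
Then \eqref{eq:par} holds. Choose an odd $k\ge3$, independent of $n$, with $\ell^{-d}(n\ell^d)^k\le n^{-2}$, and let $\tau=n^{-\eta/(k+1)}$. Then take $\gamma_+-\gamma_-\le\eta/(2k+2)$. With these choices
\begin{equation}\label{eq:order}
h^{\alpha-1}\le\tau^{k+1},\qquad\ell\le\tau,\qquad h^{\gamma_+-\gamma_-}\ge\tau^{1/2}.
\end{equation}

Let $\cG_0$ be the orthogonal projection onto gradients in $L_2(\R^d)$. If $\zeta\in C_c^\infty(\R^d)$ is radial, then by symmetry
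\[
\int(\zeta\cG_0)^k(\zeta e)=c_\zeta\,e,\qquad e\in\R^d,
\]
for a number $c_\zeta$. We need such a $\zeta$ with support in $B_1$, $\int\zeta=0$ and $c_\zeta>0$. For a unit vector $e$ put $v=\cG_0(\zeta e)$, and let $M$ be the self-adjoint operator $\cG_0\zeta\cG_0$. Then $c_\zeta=\|M^{(k-1)/2}v\|_2^2$. Suppose first that $\zeta\ge0$ and $\zeta\ne0$. If $c_\zeta=0$, then $Mv=0$, hence $\int\zeta|v|^2=0$, hence $\|v\|_2^2=\ip{\zeta e}v=0$. This means $\dv(\zeta e)=0$, which is false. So $c_\zeta>0$. Now $\zeta-R^{-d}\zeta(\cdot/R)$ has integral zero and tends to $\zeta$ in $L_2\cap L_\infty$ as $R\to\infty$. Its constant is therefore positive for large $R$, and a dilation brings its support into $B_1$.

Let $x_i$ run through the points of $3\ell\Z^d$ in the support of $F_0$, and let $\zeta_i=\zeta((\cdot-x_i)/\ell)$. Let $J_i$ be independent binomial variables with parameters $k$ and $1/2$, and put $z_i=J_i/k$ and $s_i=(-1)^{k-J_i}$. By the formula for $k$th differences,
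\begin{equation}\label{eq:mom}
\E[s_iz_i^j]=0\quad(0\le j<k),\qquad\E[s_iz_i^k]=k!/(2k)^k=:c_k .
\end{equation}
We define two priors on $\cF$ by applying Lemma \ref{lem:pert} to
\[
Z=\sum_iz_i\zeta_i,\qquad F=\pm b\sum_is_i\,\zeta_i\,F_0(x_i).
\]

We first compare the two mixture laws of the data. Replacing $T_\#P$ by $q$ changes each by at most $n^{-2}$ in total variation. The likelihood then factorizes over the disjoint balls $B(x_i,\ell)$ and their complement, where it is not random. The factor of the $i$th ball is a polynomial in $(z_i,\pm s_i)$ whose degree is at most the number of observations in that ball. By \eqref{eq:mom} and independence, the two mixture densities coincide whenever every ball contains fewer than $k$ observations. The opposite event has probability $O(\ell^{-d}(n\ell^d)^k)$. So the mixtures are at total variation distance $O(n^{-2})$. Writing $\E_\pm$ for the prior means, we conclude that every estimator satisfies
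\begin{equation}\label{eq:means}
|\E_+T(x_0)-\E_-T(x_0)|\le2\sup_\cF\E\big[|\hat T(x_0)-T(x_0)|\big]+O(n^{-2}).
\end{equation}

It remains to bound the left side from below. Let $e$ be the direction of $\cG F_0(x_0)$, and let $\Psi$ be the image under $\cG$ of $e$ times the uniform density on $B(x_0,h)$. If $F'$ is supported in $B'$, then $\cG F'$ is harmonic on $B(x_0,h)$. By the mean value property and self-adjointness, $e\cdot\cG F'(x_0)=\ip\Psi{F'}$. Lemma \ref{lem:weight} gives $\|\Psi\|_{x_0,\beta}\lesssim h^{\gamma_--1}$. Since $\Psi$ is harmonic near $B'$, it follows that $|\Psi|+|D\Psi|\lesssim h^{\gamma_--1}$ on $B'$.

By \eqref{eq:mom} and independence, the terms with $j<k$ in \eqref{eq:exp} have mean zero. For $j=k$ only products in which all indices agree survive, so that
\[
\E_\pm\big[e\cdot\cG(Z\cG)^kF(x_0)\big]=\pm b\,c_k\,\Sigma,\qquad\Sigma=\sum_i\big\langle\Psi,(\zeta_i\cG)^k(\zeta_iF_0(x_i))\big\rangle .
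\]
For $F'$ supported in $B'$, the field $(\cG-\cG_0)F'$ is harmonic on a fixed neighbourhood of $B'$. Its $L_2$-norm on $B(x_i,\ell)$ is therefore $O(\ell^{d/2}\|F'\|_2)$, which is $O(\ell\|F'\|_2)$. Replacing $\cG$ by $\cG_0$ and $\Psi$ by $\Psi(x_i)$, we see that the $i$th summand is $c_\zeta\ell^d\,\Psi(x_i)\cdot F_0(x_i)+O(\ell^{d+1}h^{\gamma_--1})$. Summation gives a Riemann sum, and
\[
\Sigma=3^{-d}c_\zeta\ip\Psi{F_0}+O(\ell h^{\gamma_--1})\gtrsim h^{\gamma_+-1}
\]
by Lemma \ref{lem:focus} and \eqref{eq:order}. Again by \eqref{eq:order}, the error in \eqref{eq:exp} is of smaller order than $\tau^kbh^{\gamma_+-1}$. Hence
\[
|\E_+T(x_0)-\E_-T(x_0)|\gtrsim\tau^kbh^{\gamma_+-1}\ge n^{-2\eta}h^\alpha .
\]
As $\eta\to0$, the exponent of the right side tends to $\kappa_3\le1/2$. So the term $O(n^{-2})$ in \eqref{eq:means} is negligible, and the theorem follows.
\end{proof}

\section{Proofs of technical lemmas}\label{app:lemmas}

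For $0<t\le1$ let $\mu(t)$ be the supremum of $\|\nabla u\|_{L_2(B_t)}/\|\nabla u\|_{L_2(B_1)}$ over all admissible $\sigma$ and all nonconstant $\sigma$-harmonic $u\in H^1(B_1)$. By Caccioppoli's inequality, the local supremum bound and Poincar\'e's inequality,
\[
r^{1-d/2}\|\nabla u\|_{L_2(B_{r/2})}\lesssim\osc_{B_r}u\lesssim r^{1-d/2}\|\nabla u\|_{L_2(B_{2r})}.
\]
So \eqref{eq:gamma} holds with exponent $s$ if and only if $\mu(t)\lesssim t^{d/2-1+s}$. Moreover $\mu$ is nondecreasing and $\mu(tt')\le\mu(t)\mu(t')$. It follows that
\begin{equation}\label{eq:mu}
t^{d/2-1+\gamma}\le\mu(t)\le C_s\,t^{d/2-1+s},\qquad s<\gamma,
\end{equation}
since a violation of the first inequality at one $t$ could be iterated to give an exponent larger than $\gamma$.

\begin{proof}[Proof of Lemma \ref{lem:reflect}]
The map $T$ is a bi-Lipschitz $C^1$-bijection of $\Omega$. So $DT(x)$ maps the tangent cone of $\Omega$ at $x$ onto that at $T(x)$. Being symmetric, it maps the normal cone at $T(x)$ onto that at $x$, and extreme rays to extreme rays. These rays are spanned by signed coordinate vectors. A positive definite matrix can map such a ray to another one only if the two coincide. Hence $x_i\in\{0,1\}$ implies $T_i(x)=x_i$ and $\partial_i\partial_j\varphi(x)=0$ for $j\ne i$. Consider the even periodic extension of $\varphi-|x|^2/2$. We have shown that those of its first and second derivatives which change sign under a reflection vanish on the corresponding face. So all of them are continuous across the faces, and the claims follow.
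\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:weight}]
Let $0<s<s'<s''<d-2+2\gamma$. We claim that every $a$-harmonic $u$ on $B(x,R)$, $R\le1$, satisfies
\begin{equation}\label{eq:decay}
\int_{B(x,r)}|\nabla u|^2\lesssim(r/R)^{s'}\int_{B(x,R)}|\nabla u|^2,\qquad r\le R .
\end{equation}
Let $u'$ have the same boundary values and be harmonic for the coefficient $\sigma(\cdot)\,DS(x)^{-1}$. A linear change of variables makes this coefficient scalar and admissible. So by \eqref{eq:mu}, $u'$ satisfies \eqref{eq:decay} with exponent $s''$. The energy estimate gives $\|\nabla(u-u')\|_2\lesssim R^{\min(1,\alpha-1)}\|\nabla u\|_2$ on $B(x,R)$. Hence the energy of $u$ on $B(x,tR)$ is at most $C(t^{s''}+R^{2\min(1,\alpha-1)})$ times that on $B(x,R)$. For a small fixed $t$ and all sufficiently small $R$ this factor is at most $t^{s'}$. Iteration proves \eqref{eq:decay}.

Let $O_j=\{y\in\TT\mid2^{-j-1}<|y-x|\le2^{-j}\}$. The field $\cG_a(F1_{O_j})$ is the gradient of a function which is $a$-harmonic on $B(x,2^{-j-1})$. By $L_2$-boundedness and \eqref{eq:decay},
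\[
2^{is/2}\|\cG_aF\|_{L_2(O_i)}\lesssim\sum_j2^{(i-j)s/2-\max(i-j,0)s'/2}\ 2^{js/2}\|F\|_{L_2(O_j)} .
\]
The coefficients are summable in $i-j$, and Young's inequality gives $\|\cG_aF\|_{x,-s}\lesssim\|F\|_{x,-s}$. The bound for the exponent $s$ follows by duality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:amp}]
By duality, $t_I^{d/2}A(I)=\sup_{|H|\le g}\|\cG_aH\|_{L_2(I)}$. For $t>1/4$ the claim follows from $L_2$-boundedness. Otherwise, since $\beta\le d$, it suffices to show for each dyadic cube $J$ of side $r\in[t,1/4]$ that
\begin{equation}\label{eq:goal}
\Big(\sum_{I\subset J,\ t_I=t}t^dA(I)^2\Big)^{1/2}\lesssim\log(2/t)\,r^{\beta/2}\|g\|_* .
\end{equation}
Write $cI$ for the concentric dilate of a cube. For $I\subset I'\subset J$ let $\pi(I,I')$ be the supremum of $\|\nabla u\|_{L_2(I)}$ over all $a$-harmonic $u$ on $3I'$ with $\|\nabla u\|_{L_2(3I')}\le1$. We bound these numbers by a trace argument as in \citet{Li}. Let $(u_i)$ be an orthonormal basis, for the Dirichlet inner product, of the $a$-harmonic functions in $H^1(3I')$ with mean zero. By the local supremum bound and Poincar\'e's inequality, evaluation at a point of $2I'$ has squared norm $O(t_{I'}^{2-d})$ on this space. That is, $\sum_iu_i^2\lesssim t_{I'}^{2-d}$ on $2I'$. The inequalities of Cauchy--Schwarz and Caccioppoli now give
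\begin{equation}\label{eq:trace}
\sum_{I\subset I',\ t_I=t}\pi(I,I')^2\le\sum_i\int_{I'}|\nabla u_i|^2\lesssim t_{I'}^{-2}\int_{2I'}\sum_iu_i^2\lesssim1 .
\end{equation}

Let $I=I_0\subset\cdots\subset I_M=J$ be the chain of dyadic ancestors. Split $H$ into its restrictions to $3I_0$, to the sets $3I_{j+1}\setminus3I_j$, and to the complement of $3J$. For the last piece $H'$, Lemma \ref{lem:weight} at the centre $x$ of $J$ gives
\[
\|\cG_aH'\|_{L_2(3J)}^2\lesssim r^\beta\int_{|y-x|\ge r}g(y)^2|y-x|^{-\beta}\dd y\lesssim r^\beta\log(2/r)\|g\|_*^2 .
\]
For the other pieces we use $L_2$-boundedness. Thus
\[
t^{d/2}A(I)\lesssim\|g\|_{L_2(3I)}+\sum_{j<M}\pi(I,I_j)\|g\|_{L_2(3I_{j+1})}+\pi(I,J)\,r^{\beta/2}\log^{1/2}(2/r)\|g\|_* .
\]
Take the Euclidean norm over $I\subset J$. By \eqref{eq:trace} and bounded overlap, each of the first $M+1$ terms contributes $O(\|g\|_{L_2(3J)})=O(r^{\beta/2}\|g\|_*)$. The last term is controlled by \eqref{eq:trace} as well. Since $M\lesssim\log(2/t)$, this proves \eqref{eq:goal}.
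\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sob}]
The first bound follows from the Sobolev inequality $\|w\|_2\lesssim\|\nabla w\|_{2d/(d+2)}$ and H\"older's inequality. For compactly supported $f$ we have $d\int f^2=-2\int f\,(y-x)\cdot\nabla f$, whence $\|f\|_2\le\|\nabla f\|_{x,2}$. Apply this to $f=\chi(w-c)$, where $\chi$ is a cut-off function between $B(x,1/4)$ and $B(x,1/2)$, and $c$ is the mean of $w$ on $\TT\setminus B(x,1/4)$. Together with Poincar\'e's inequality on the latter set we obtain $\|w\|_2\le\|w-c\|_2\lesssim\|\nabla w\|_{x,2}$.
\end{proof}

The densities of Lemma \ref{lem:focus} are obtained by nesting copies of a single coefficient. If $\sigma$ is admissible on $\R^d$ and equals one outside a bounded set, and if $|e|=1$, let $u_e$ be the $\sigma$-harmonic function on $\R^d$ with $\nabla u_e-e\in L_2$. By the Lax--Milgram lemma it exists, is unique up to a constant, and satisfies $\|\nabla u_e-e\|_2\lesssim\|\sigma-1\|_2$.

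\begin{lemma}\label{lem:block}
There is $c>0$ such that for some arbitrarily small values of $r$ there are a unit vector $e$ and a smooth admissible $\sigma$, equal to one on $B_r$ and outside $B_1$, with $|\nabla u_e(0)|\ge c\,\mu(r)\,r^{-d/2}$.
\end{lemma}

\begin{proof}
By the lower bound in \eqref{eq:mu} there are arbitrarily small $t$ with $\mu(8t)\le8^d\mu(t)$. Fix such a $t$ and write $\mu=\mu(t)$. No constant below depends on $t$. Choose an admissible $\sigma$, a $\sigma$-harmonic $u$ with $\|\nabla u\|_{L_2(B_1)}=1$, and a field $F$ supported in $B_t$ with $\|F\|_2=1$ and $\ip F{\nabla u}\ge\mu/2$. Put $\sigma=1$ outside $B_1$. Let $w$ solve $\dv(\sigma\nabla w)=\dv F$ on $\R^d$ with $\nabla w\in L_2$. We shall modify $\sigma$ several times, and $w$ and $u_e$ always refer to the current coefficient.

We use the following stability property. Let $f$ be $w$ or $u_e$, let it be $\sigma$-harmonic on a fixed ball or annulus $O$, and let $O'\subset O$ be a fixed compact set. Change $\sigma$ admissibly on a set $E\subset O'$. Then $\nabla f$ changes in $L_2(\R^d)$ by $O(\|\nabla f\|_{L_2(E)})$. By \citet{Mey}, $\|\nabla f\|_{L_s(O')}\lesssim\|\nabla f\|_{L_2(O)}$ for some fixed $s>2$. So the change is $o(1)\|\nabla f\|_{L_2(O)}$ as the measure of $E$ tends to zero. The old and the new solution both obey De Giorgi's H\"older estimate. With Poincar\'e's inequality it follows that the increments $f(y_1)-f(y_2)$, $y_i\in O'$, also change by $o(1)\|\nabla f\|_{L_2(O)}$, uniformly in $\sigma$.

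\smallskip
\noindent\emph{Step 1: Making $w$ large at a distance.} Let $H$ vanish on $B_{1/8}$, and let $z$ solve $\dv(\sigma\nabla z)=\dv H$ with $\nabla z\in L_2$. Then $z$ is $\sigma$-harmonic on $B_{1/8}$, and $|\ip H{\nabla w}|=|\ip F{\nabla z}|\lesssim\mu(8t)\|H\|_2$. Hence for every admissible coefficient
\begin{equation}\label{eq:outer}
\|\nabla w\|_{L_2(\R^d\setminus B_{1/8})}\lesssim\mu .
\end{equation}
Let $\chi$ be a cut-off function between $B_{1/2}$ and $B_1$, and let $u$ and $w$ have mean zero on $B_1\setminus B_{1/2}$. Testing the equation for $w$ with $\chi u$ and that for $u$ with $\chi w$ gives
\[
\mu/2\le\ip F{\nabla u}=\int\sigma\nabla\chi\cdot(u\nabla w-w\nabla u)\lesssim\|\nabla w\|_{L_2(B_1\setminus B_{1/2})} .
\]
By Caccioppoli's inequality there are points with $1/4\le|y_1|,|y_2|\le2$ and $|w(y_1)-w(y_2)|\gtrsim\mu$. Set $\sigma=1$ on tubes of small fixed width around the rays $\{\lambda y_i\mid\lambda\ge1\}$. By the stability property and \eqref{eq:outer}, still $|w(y_1)-w(y_2)|\gtrsim\mu$. Now $w$ is harmonic on the connected union of these tubes with $\{|y|>1\}$. For each fixed $R\ge2$ this implies
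\begin{equation}\label{eq:far}
\max_{R\le|y|\le2R}|\nabla w(y)|\ge c_R\,\mu .
\end{equation}
Otherwise take a sequence of counterexamples along which $y_1$ and $y_2$ converge. By \eqref{eq:outer}, a subsequence of the fields $\nabla w/\mu$ converges locally uniformly on the limiting connected open set. The limit is harmonic and vanishes on an annulus, hence everywhere. This contradicts $|w(y_1)-w(y_2)|\gtrsim\mu$.

\smallskip
\noindent\emph{Step 2: Coupling to a constant field.} The field $\nabla u_e-e$ is harmonic outside $B_1$ and bounded in $L_2$. So we can fix $R$ such that $|\nabla u_e-e|\le1/4$ outside $B_{R-1}$ for all $e$. Let $e$ be the direction of $\nabla w$ at a point where the maximum in \eqref{eq:far} is attained. Near this point $|D^2w|\lesssim\mu$. Hence $\nabla u_e\cdot\nabla w\gtrsim\mu$ on a ball $B^*$ of small fixed radius around it. Let $u_e'$ belong to the coefficient $\sigma+s1_{B^*}$, where $0<s\le\rho_2-1$. Then $\|\nabla(u_e'-u_e)\|_2\lesssim s$, and
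\[
\ip F{\nabla(u_e'-u_e)}=-s\int_{B^*}\nabla u_e'\cdot\nabla w=-s\int_{B^*}\nabla u_e\cdot\nabla w+O(s^2\mu).
\]
For a small fixed $s$, one of the two coefficients therefore satisfies $|\ip F{\nabla u_e}|\gtrsim\mu$. We continue with that one. It has
\[
\mu\lesssim\|\nabla u_e\|_{L_2(B_t)}\le\|\nabla u_e\|_{L_2(B_{8t})}\lesssim\mu(8t)\lesssim\mu .
\]

\smallskip
\noindent\emph{Step 3: Creating a constant core.} By Caccioppoli's inequality there are $z_1,z_2\in B_{2t}$ with $|u_e(z_1)-u_e(z_2)|\gtrsim\mu t^{1-d/2}$. Set $\sigma=1$ on the $2c't$-neighbourhood of the segment $[z_1,z_2]$. By the stability property, rescaled to $O=B_{8t}$, the lower bound persists for a small fixed $c'$. It also persists under a sufficiently fine mollification of $\sigma$, since the solutions converge in energy and are equicontinuous. Now $\sigma$ is smooth and equals one on the $c't$-neighbourhood of the segment and outside $B_{2R+2}$. At some point of the segment $|\nabla u_e|\gtrsim\mu t^{-d/2}$. Move this point to the origin and shrink by the factor $2R+3$. This gives the claim with $r=c't/(2R+3)$, since $r\asymp t$ and $\mu(r)\le\mu$.
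\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:focus}]
Choose any closed ball $B'$ in the interior of $\Omega$ with $x_0\notin B'$. We first find $F_0$ with $\cG_1F_0(x_0)\ne0$, where $\cG_1$ belongs to the coefficient one. Let $B$ be a small ball around $x_0$, and let $\Psi$ be the image under $\cG_1$ of a unit vector $e$ times the uniform density on $B$. Then $e\cdot\cG_1F_0(x_0)=\ip\Psi{F_0}$ for $F_0$ supported in $B'$. If $\Psi$ vanished on $B'$, it would vanish outside $B$ by analyticity. Being a gradient, it would then have integral zero. But testing with the function $e\cdot x$ gives $\int e\cdot\Psi=1$. So a suitable $F_0$ exists.

Let $r$ and $\sigma$ be as in Lemma \ref{lem:block}, and let $R_j=(\vartheta r)^jR_0$. The small constants $\vartheta$, $r$ and $R_0$ will be chosen in this order. Let $M$ be the largest index with $R_M\ge h$. Start from $p^0=1+\lambda\zeta_0$, where $\zeta_0$ is a fixed smooth function with integral one, supported away from $x_0$, $B'$ and $\partial\Omega$, and where
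\[
\lambda=-\sum_{j<M}R_j^d\int(\sigma-1)=O(R_0^d).
\]
Given $p^j$, write $\nabla u^j=\cG_{p^j}F_0$ and $\xi_j=\nabla u^j(x_0)$. To obtain $p^{j+1}$, replace $p^j=1$ on $B(x_0,R_j)$ by a rescaled copy of $\sigma$, rotated so that the vector $e$ of Lemma \ref{lem:block} points along $\xi_j$. Let $p_h=p^M$. By the choice of $\lambda$ it has integral one, and for small $R_0$ it lies in $\cP$. The $j$th copy differs from one only where $rR_j\le|x-x_0|\le R_j$. This gives all claims except the lower bound on $|\xi_M|$.

We show by induction that
\begin{equation}\label{eq:ind}
|\nabla u^j-\xi_j|\le\vartheta^{1/2}|\xi_j|\quad\text{on }B(x_0,R_j),\qquad|\xi_{j+1}|\ge\tfrac c2\,\mu(r)\,r^{-d/2}|\xi_j| .
\end{equation}
For small $R_0$ we have $|\xi_0|\gtrsim1$, and the first inequality holds for $j=0$. Suppose that it holds for $j$. Change coordinates and normalize so that $x_0=0$, $R_j=1$ and $\xi_j=e$. On $B_{1/\vartheta}$ we then have $p^j=1$, $p^{j+1}=\sigma$ and $F_0=0$. The implied constants in the rest of this induction do not depend on $r$ or $\vartheta$.

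The difference $z=u^{j+1}-u^j$ solves $\dv(p^{j+1}\nabla z)=-\dv((\sigma-1)\nabla u^j)$, so $\|\nabla z\|_2\lesssim1$. Hence $y=z-(u_e-e\cdot x)$ has bounded energy on $B_{1/\vartheta}$, where it solves
\[
\dv(\sigma\nabla y)=-\dv\big((\sigma-1)(\nabla u^j-e)\big).
\]
Split $y$ into the solution with zero boundary values, whose gradient has norm $O(\vartheta^{1/2})$, and a $\sigma$-harmonic function of bounded energy. This gives
\[
\|\nabla(u^{j+1}-u_e)\|_{L_2(B_1)}\le\|\nabla y\|_{L_2(B_1)}+\|\nabla u^j-e\|_{L_2(B_1)}\lesssim\vartheta^{1/2}+\mu(\vartheta).
\]
Both $u^{j+1}$ and $u_e$ are $\sigma$-harmonic on $B_1$ and harmonic on $B_r$. By the definition of $\mu$ and the interior estimates for harmonic functions,
\[
|\xi_{j+1}-\nabla u_e(0)|\lesssim\big(\vartheta^{1/2}+\mu(\vartheta)\big)\mu(r)r^{-d/2},\qquad\sup_{B_{\vartheta r}}|\nabla u^{j+1}-\xi_{j+1}|\lesssim\vartheta\,\mu(r)r^{-d/2}.
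\]
By \eqref{eq:mu}, $\mu(\vartheta)\to0$ as $\vartheta\to0$. For a small $\vartheta$, independent of $r$, Lemma \ref{lem:block} therefore gives the second inequality in \eqref{eq:ind} for $j$, and then the first one for $j+1$.

Finally choose $r$ so small that $\frac c2r^{\gamma-1}\ge(\vartheta r)^{\gamma_+-1}$. By \eqref{eq:mu} and \eqref{eq:ind},
\[
|\cG_{p_h}F_0(x_0)|=|\xi_M|\ge(R_M/R_0)^{\gamma_+-1}|\xi_0|\gtrsim h^{\gamma_+-1}. \qedhere
\]
\end{proof}

\end{document}
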